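\documentclass{amsart}
\usepackage{amssymb,amsfonts,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}\def\Q{\mathbb{Q}}\def\R{\mathbb{R}}\def\C{\mathbb{C}}
\def\A{\mathbb{A}}\def\bP{\mathbb{P}}\def\bK{{\mathbf{K}}}
\def\fa{{\mathfrak{a}}}\def\fc{{\mathfrak{c}}}\def\fd{{\mathfrak{d}}}
\def\fe{{\mathfrak{e}}}\def\fg{{\mathfrak{g}}}\def\fm{{\mathfrak{m}}}
\def\fn{{\mathfrak{n}}}\def\fo{{\mathfrak{o}}}\def\fp{{\mathfrak{p}}}
\def\fq{{\mathfrak{q}}}\def\fu{{\mathfrak{u}}}\def\fz{{\mathfrak{z}}}
\def\cG{{\mathcal{G}}}\def\cL{{\mathcal{L}}}\def\cP{{\mathcal{P}}}
\def\cR{{\mathcal{R}}}\def\cS{{\mathcal{S}}}\def\cU{{\mathcal{U}}}
\def\cX{{\mathcal{X}}}\def\cY{{\mathcal{Y}}}\def\cZ{{\mathcal{Z}}}
\def\Ad{{\mathrm{Ad}}}\def\ad{{\mathrm{ad}}}\def\vol{{\mathrm{vol}}}
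\def\Gal{{\mathrm{Gal}}}\def\Pic{{\mathrm{Pic}}}\def\N{{\mathrm{N}}}
\def\d{{\mathrm{d}}}\def\bsl{\backslash}\def\eps{\varepsilon}
\def\Re{\operatorname{Re}}
\DeclareMathOperator*{\CT}{CT}

\begin{document}
\pagestyle{plain}

\title{The contributions of unipotent monodromy classes to the geometric side of the Arthur trace formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every connected reductive group over a number field, the contribution of each unipotent class to the Arthur trace formula is divided according to Galois monodromy, and each part is expressed by zeta integrals. The degree of each part in the truncation parameter is determined exactly, as is the order of the corresponding pole of its prehomogeneous zeta integral.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Hoffmann \cite{Ho1} proposed to express the unipotent terms of the trace formula by zeta integrals of prehomogeneous vector spaces, after dividing the rational points of each geometric class into truncation classes. Finis, Hoffmann and Wakatsuki \cite[Theorem 2.1]{FHW} expressed the contribution of the whole subregular class of split $G_2$ by Shintani's zeta integral for binary cubic forms. They left the individual truncation classes open \cite[Remark 2.3]{FHW}.

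This paper treats every unipotent class of every connected reductive group. We divide its rational points into monodromy classes, which refine the truncation classes. Theorem \ref{main} shows that each of them has a convergent contribution, and gives a closed formula for it in terms of untruncated zeta integrals. Theorem \ref{order} computes its degree in the truncation parameter, and the pole order of the prehomogeneous zeta integral, from the ramification of a finite covering. For $G_2$, the formula of \cite{FHW} splits into four identities. For $F_4$ and $E_8$, we obtain the pole orders for quartic and quintic algebras with any prescribed Galois group.

Poisson summation cannot be applied to a monodromy class. We count lattice points in the cusps instead, using an effective Hilbert irreducibility theorem \cite{CDHNV} and a uniform version of Ekedahl's sieve \cite{Ek}. The combinatorics of truncation is Arthur's \cite{A1,A2}. The use of damping factors, and the shape of the limit formula, follow the treatment of the principal class in \cite{Ho1}. The pole order is found through birational induction of nilpotent covers \cite{LMM,Mat} and a wall-crossing argument modelled on Namikawa's \cite{Na}. The answer is a number of crepant divisors, as the conjectures of Manin and Malle would suggest (see \cite{Ya}).

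For whole geometric classes, convergence is due to Finis and Lapid \cite{FL1} and to Chaudouard \cite{Ch1}. Formulas with zeta integrals were obtained for the symplectic group of rank two in \cite{HW}, and for $\mathrm{GL}(n)$ in \cite{Ch2,Ch3}, where the last paper determines all global coefficients. For the convergence of prehomogeneous zeta integrals, see \cite{Sa,FL2}. The cubic zeta integral was decomposed by Taniguchi \cite{Ta}. The quartic one was studied in \cite{Yu,ST}, and Bhargava \cite{Bh1,Bh2} counted the quartic and quintic rings with Galois groups $S_4$ and $S_5$.

\section{Main results}

Let $G$ be a connected reductive group over a number field $F$ with adele ring $\A$. We write $X^*(\cdot)$ for character groups and $X^*(\cdot)_F$ for their $F$-rational parts. Only the adjoint action matters, so we divide by the split part of the centre and assume that $X^*(G)_F=0$.

Fix a minimal parabolic subgroup $P_0$ and an admissible maximal compact subgroup $\bK$. Unless stated otherwise, $P=MN$, $P'=M'N'$, $P_1=M_1N_1,\dots$ are standard parabolic $F$-subgroups. The symbols $A_P$, $\fa_P$, $\fa_{P_1}^P$, $H_P$, $\Delta_0^P$, $\tau_{P_1}^P$, $\widehat\tau_{P_1}^P$ and $F^P(g,T)$ are those of \cite{A1}, and $\delta_P$ is the modulus character. The group $\bK$ and the adelic quotients of unipotent groups have volume one. The remaining measures are compatible with the Iwasawa decomposition. Define rational functions of $\mu$ by
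\[
\theta_P(\mu)^{-1}=\int_{\fa_P}\widehat\tau_P(H)e^{-\mu(H)}\d H,\qquad
\widehat\theta_{P_1}^P(\mu)^{-1}=\int_{\fa_{P_1}^P}\tau_{P_1}^P(H)e^{-\mu(H)}\d H .
\]
Groups act on the right, so $X\cdot g=\Ad(g^{-1})X$. For $f\in C_c^\infty(G(\A))$ and nilpotent $X$, we write $f(X)$ for $f(\exp X)$ and put $f_\bK(X)=\int_\bK f(X\cdot k)\,\d k$.

Let $C\subset\fg$ be a geometric nilpotent orbit with $C(F)\ne\emptyset$, and let $\fg=\bigoplus\fg_i$ be its Jacobson--Morozov grading. We may assume that the canonical parabolic subgroup $Q=LU$, with Lie algebra $\fg_{\ge0}$, is standard. The space $V=\fg_2$ is prehomogeneous under $L$, with open orbit $V^0=V\cap C$. The nilradical of the canonical parabolic subalgebra of a nilpotent element $X$ is denoted by $\fu(X)$.

For $X\in C(\bar F)$, let $\cP_X$ be the finite set of all parabolic subgroups $P$ over $\bar F$ such that $X\in\fp$ and $C$ meets $X+\fn$ in a dense subset. Let $P^0_{X+\fn}$ be the connected stabilizer of this coset in $P$. Fix $X_0\in C(F)$. The finite equivariant \'etale coverings of $C$ are classified by the group $\pi_0(G_{X_0})(\bar F)\rtimes\Gal(\bar F/F)$. Choose any finite quotient $\cG$ of this group through which its action on
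\begin{equation}\label{set}
\bigsqcup_{P\in\cP_{X_0}}X^*(P^0_{X_0+\fn})
\end{equation}
factors, and let $\tilde C\to C$ be the corresponding Galois covering. Each point $X$ of the scheme $C$ has a decomposition group $\Gamma(X)\subset\cG$, defined up to conjugacy. The nonempty fibres of $X\mapsto\Gamma(X)$ on $C(F)$ are the \emph{monodromy classes}.

Fix a monodromy class $O$, with group $\Gamma$. If $Y\in\fm(F)$ and $C$ is dense in $Y+\fn$, let $\Gamma_P(Y)$ be the decomposition group of the generic point of $Y+\fn$. Let $O_P$ be the set of those $Y$ for which $\Gamma_P(Y)$ is conjugate to $\Gamma$. For sufficiently regular $T\in\fa_{P_0}$, we define
\begin{multline}\label{JO}
J_O^T(f)=\int_{G(F)\bsl G(\A)}\sum_P(-1)^{\dim\fa_P}\sum_{\delta\in P(F)\bsl G(F)}\widehat\tau_P(H_P(\delta g)-T)\\
\times\sum_{Y\in O_P}\int_{Y+\fn(\A)}f(X\cdot\delta g)\,\d X\,\d g .
\end{multline}
The usual contribution $J_C^T(f)$ is the same expression with all $Y$ for which $C$ is dense in $Y+\fn$.

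The zeta integrals are attached to the covering $D=\tilde C/\Gamma$. For $Y\in O_P$, it has exactly $w=[N_\cG(\Gamma):\Gamma]$ sections $\sigma$ over $C\cap(Y+\fn)$ that are defined over $F$. Let $\cS_P$ be the set of these pairs $y=(Y,\sigma)$. Section \ref{covers} shows that there is a unique equivariant morphism $\nu:D\to P\bsl G$ which sends the image of $\sigma$ to the base point. We call $\nu$ the \emph{type} of $y$, put $P_\nu=P$, and write $\cS_\nu$ for the set of pairs of this type. There are finitely many types. A type is \emph{elliptic} if $X^*(M_Y^0)_F$ has rank $\dim\fa_P$.

Choose equivariant $F$-morphisms $\Theta_j:D\to\bP(W_j)$, $0\le j\le h$, where each $W_j$ is a representation of $G$ with a $\bK$-invariant adelic height $\|\cdot\|$. We require that their classes span the space $\Lambda$ of Lemma \ref{pic}, which can always be arranged. We take for $\Theta_0$ the line $\det\fu(X)$ in $\bigwedge\fg$, and normalize the height so that $\det\fg_{>0}$ has height one.

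For $y\in\cS_\nu$, represent $\Theta_j\circ\sigma$ by a polynomial map $\phi_{y,j}:Y+\fn\to W_j$ with coprime components. This map is unique up to $F^\times$. Hence there is an $F$-character $\chi_{y,j}$ with
\begin{equation}\label{chi}
\phi_{y,j}(X\cdot p)=\chi_{y,j}(p)\,\phi_{y,j}(X)\cdot p\qquad(p\in M_Y^0N).
\end{equation}
The restrictions of these characters to $A_P$ define a linear map $\chi_\nu:\fa_P\to\R^{h+1}$. For a complex linear form $\lambda$ on $\R^{h+1}$, put $\lambda_\nu=\lambda\circ\chi_\nu$. The vector
\[
t_y(X,g)=\big(\log\|\phi_{y,j}(X)\cdot g\|\big)_{0\le j\le h}
\]
is finite for almost all $X\in Y+\fn(\A)$, by \eqref{tail} below. We set
\[
Z_\nu(f,\lambda)=\frac1w\int_{M(F)\bsl M(\A)^1}\sum_{y\in\cS_\nu}\int_{Y+\fn(\A)}f_\bK(X\cdot m)\,e^{\lambda(t_y(X,m))}\,\d X\,\d m .
\]

\begin{thm}\label{main}
Let $O$ be any monodromy class and let $f\in C_c^\infty(G(\A))$.
\begin{enumerate}
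\item The integral \eqref{JO} converges absolutely and is a polynomial in $T$. We have $J_C^T(f)=\sum_OJ_O^T(f)$. If $T\to\infty$ in a closed subcone of the open positive chamber, then for some $\eps>0$
\[
J_O^T(f)-\int_{G(F)\bsl G(\A)}F^G(g,T)\sum_{X\in O}f(X\cdot g)\,\d g\ll e^{-\eps\|T\|}.
\]
\item There is $\eta>0$ with the following property. For each elliptic $\nu$, the integral $Z_\nu(f,\lambda)$ converges absolutely when $\Re\lambda$ has norm less than $\eta$ and lies in a certain nonempty open cone. It continues meromorphically to $\|\Re\lambda\|<\eta$, with poles on finitely many hyperplanes through $0$.
\item We have
\[
J_O^T(f)=\lim_{\lambda\to0}\ \sum_{\nu\ \mathrm{elliptic}}(-1)^{\dim\fa_{P_\nu}}\,\frac{e^{-\lambda_\nu(T)}}{\theta_{P_\nu}(\lambda_\nu)}\,Z_\nu(f,\lambda),
\]
and the sum is holomorphic for $\|\Re\lambda\|<\eta$.
\end{enumerate}
\end{thm}

For $P_\nu=G$ and $\lambda=(s,0,\dots,0)$, the integral $Z_\nu(f,\lambda)$ unfolds to the part of the prehomogeneous zeta integral that belongs to $O$:
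\begin{equation}\label{ZO}
Z_O(f,s)=\int_{L(F)\bsl L(\A)}\big|\det\Ad(l)_{\fg_1+\fg_2}\big|^{-1}\delta_Q(l)^{-s}\sum_{x\in O\cap V(F)}\varphi(x\cdot l)\,\d l,
\end{equation}
where $\varphi(x)=\int_{\fg_{>2}(\A)}f_\bK(x+x')\,\d x'$.

We attach two integers to $O$. Let $r(O)$ be the rank of $X^*(G_X^0)_F$ for $X\in O$. If $r(O)>0$, the stabilizers have infinite covolume, so \eqref{ZO} has no domain of convergence. Next, put $p_i(x)=\det((\ad\,x)^i:\fg_{-i}\to\fg_i)$ for $x\in V$. Let $S$ run over the $F$-irreducible components of $V\setminus V^0$ on which $p_1$ does not vanish identically. Let $I_S\subset\cG_S\subset\cG$ be the inertia and decomposition groups of a prime above $S$ in the restriction of $\tilde C$ to $V^0$. We set
\[
b(O)=\sum_S\#\{\gamma\in\Gamma\bsl\cG/\cG_S\mid\gamma I_S\gamma^{-1}\subset\Gamma\}.
\]
Below, the degree and the pole order mean their maxima over $f$. They are attained by every $f\ge0$ which is positive on a sufficiently large compact set.

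\begin{thm}\label{order}
The polynomial $J_O^T(f)$ has degree $b(O)+r(O)$. If $r(O)=0$, then $Z_O(f,s)$ converges absolutely for $\Re s>0$ and continues meromorphically to $\Re s>-\eta$. Its only possible pole there is $s=0$, and the order of this pole is $b(O)$.
\end{thm}

In particular, $O$ needs no truncation if and only if $b(O)=r(O)=0$.

For the orbits $G_2(a_1)$, $F_4(a_3)$ and $E_8(a_7)$ of the split groups, the $L(F)$-orbits in $V^0(F)$ correspond to \'etale algebras of degree $n=3$, $4$ and $5$, respectively \cite{WY}. For $\Gamma\subset S_n$, let $J_\Gamma^T$ and $Z_\Gamma$ be the parts that belong to the algebras with Galois group conjugate to $\Gamma$. We write $\CT$ for the constant Laurent coefficient, and $\vol_M$ for the volume of $M(F)\bsl M(\A)^1$.

\begin{cor}\label{g2}
Let $C=G_2(a_1)$. Let $P_1$ and $P_2=Q$ be the maximal standard parabolic subgroups, with fundamental weights $\varpi_1$ and $\varpi_2$. Give $\fa_{P_j}$ the measure $\d\varpi_j$ and put $T_j=\varpi_j(T)$. Then $J_\Gamma^T(f)=Z_\Gamma(f,0)$ for $\Gamma=1$ and $\Gamma=A_3$, while
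\begin{align*}
J_{S_2}^T(f)&=\CT_{s=0}Z_{S_2}(f,s)+\vol_{M_1}\int_{\fn_1(\A)}f_\bK(X)\,(T_1-\log\|\bar X\|)\,\d X,\\
J_{S_3}^T(f)&=\CT_{s=0}Z_{S_3}(f,s)+T_2\,\vol_{M_2}\int_{\fn_2(\A)}f_\bK(X)\,\d X .
\end{align*}
Here $\bar X$ is the image of $X$ in $\fn_1/[\fn_1,\fn_1]$. The height is $\bK\cap P_1(\A)$-invariant and equals one on a rational highest weight vector.
\end{cor}

The sum of these four identities is \cite[Theorem 2.1]{FHW}, whose variable is our $2+3s$.

\begin{cor}\label{malle}
For $n=3,4,5$ and every $\Gamma\subset S_n$, the pole order of $Z_\Gamma(f,s)$ at $s=0$ and the degree of $J_\Gamma^T(f)$ both equal the number of $\Gamma$-conjugacy classes of transpositions in $\Gamma$.
\end{cor}

\begin{rem}\normalfont
The $F$-rational members of $\cP_X$ are the fixed points of $\Gamma(X)$. Thus the monodromy class of $X$ determines which parabolic subgroups take part in its truncation, and each truncation class of \cite[Section 3.3]{Ho1} is a finite union of monodromy classes.
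\end{rem}

\begin{rem}\normalfont
We do not determine the best value of $\eta$. Nor do we compare the logarithms of heights with Arthur's local weight factors, which would be needed to read off global coefficients in his normalization.
\end{rem}

\section{Coverings of nilpotent orbits}\label{covers}

We use the following facts from \cite{LS,Ho2}. The set $\cP_X$ is finite. For $P\in\cP_X$, the group $P^0_{X+\fn}$ contains $G_X^0$ and acts transitively on $C\cap(X+\fn)$. If $X\in Y+\fn$ with $Y\in\fm$, this group is $M_Y^0N$.

Suppose that $C$ is dense in $Y+\fn$, that $P\subset P'$, and that $X\in C(F)$ lies in $Y'+\fn'\subset Y+\fn$. Decomposition groups decrease under specialization, so up to conjugacy
\begin{equation}\label{chain}
\Gamma(X)\subset\Gamma_{P'}(Y')\subset\Gamma_P(Y).
\end{equation}
By Hilbert's irreducibility theorem, equality holds for a Zariski dense set of $X$. In particular, $Y$ belongs to $O_P$ for exactly one monodromy class $O$.

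Let $z\in D(F)$ lie above $X\in O$. Since $D$ is connected and has a rational point, $D=G_z\bsl G$. The group $\pi_0(G_z)(\bar F)\rtimes\Gal(\bar F/F)$ acts through $\Gamma$ on the set \eqref{set} attached to $X$, and the Galois group alone maps onto $\Gamma$. Hence, for every $F$-rational $P\in\cP_X$,
\begin{equation}\label{fix}
G_z\subset P,\qquad G_z\text{ acts trivially on }X^*(P^0_{X+\fn})_F .
\end{equation}

Let $y=(Y,\sigma)\in\cS_P$. The section $\sigma$ is equivariant under the connected group $M_Y^0N$, and its image contains a point $z$ as above. By \eqref{fix}, the type $\nu$ of $y$ exists. There are finitely many types because $\cP_X$ is finite. Two pairs of the same type are conjugate under $P(\bar F)$, so $\chi_\nu$ is well defined.

If $P\subset P'$, the composite $\nu'$ of $\nu$ with $P\bsl G\to P'\bsl G$ is again a type. Indeed, restrict $\sigma$ to a coset $Y'+\fn'$ with equality in \eqref{chain}. We then write $\nu\le\nu'$. We can choose $Y'$ so that the components of each $\phi_{y,j}$ remain coprime, whence
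\begin{equation}\label{res}
\chi_{\nu'}=\chi_\nu|_{\fa_{P'}} .
\end{equation}

The variety $\cR=\fg_{\ge2}\times^QG$ is smooth and projective over $\fg$, and it contains $C$ as its open orbit. The top power $\omega$ of the Kirillov form is regular on $\cR$ and vanishes exactly where $p_1=0$ (cf.\ \cite{Pa}). In fact, the form pairs $\fg_{\ge2}$ perfectly with $\fg_{\le-2}$, and what remains is the form $\langle x,[\cdot,\cdot]\rangle$ on $\fg_{-1}$.

In the normalization of $\cR$ in $D$, let $D^+$ be the open set on which $p_1\ne0$ and the map to $\cR$ is \'etale. It is a smooth quasi-projective $G$-variety. By the definition of $b(O)$, the complement $D^+\setminus D$ contains exactly $b(O)$ prime divisors.

The prime divisors of $D^+$ have an intrinsic description, over $F$ as well as over $\C$: \emph{they are the divisorial valuations of the function field of $D$ which are nonnegative on the polynomials on $\fg$ and at which $\omega$ has order zero.} To see this, let $v$ be the normalized restriction to $C$ of a divisorial valuation $\tilde v$ which is nonnegative on those polynomials, and let $e$ be the ramification index. Then $1+\mathrm{ord}_{\tilde v}\,\omega=e(1+\mathrm{ord}_v\,\omega)$, and $1+\mathrm{ord}_v\,\omega$ is at least the codimension of the centre of $v$ in $\cR$.

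An equivariant morphism $\Theta:D\to\bP(W)$ extends to $D^+$ outside codimension two, so it has a class $[\Theta]\in\Pic(D^+)$. Such classes span $\Pic(D^+)\otimes\Q$, since every ample class has a multiple of this form. Let $\chi_{y,\Theta}$ be the character attached to $\Theta$ as in \eqref{chi}.

\begin{lem}\label{pic}
The space $\Lambda=\Pic(D^+)\otimes\Q$ has dimension $b(O)+r(O)$. For each $y\in\cS_P$, there is a linear surjection $\Lambda\to X^*(M_Y^0)_F\otimes\Q$ which sends every $[\Theta]$ to $\chi_{y,\Theta}$.
\end{lem}

\begin{proof}
Since $X^*(G)_F=0$, a homogeneous space $G'\bsl G$ has no nonconstant units over $F$, and $\Pic(G'\bsl G)\otimes\Q=X^*(G')_F\otimes\Q$. By \eqref{fix} for $P=G$, the rank of $\Pic(D)$ is $r(O)$. The boundary divisors of $D^+$ are linearly independent in $\Lambda$, and the first assertion follows.

Choose $z=\sigma(X)$ with $X\in O$. Put $P_y=G_zM_Y^0N$ and $\cY^0=(Y+\fn)\times^{P_y}G$. The equivariance of $\sigma$ gives $P_y\cap G_X=G_z$, so $D$ is the open orbit of $\cY^0$. The variety $\cY^0$ is \'etale over $(Y\cdot M+\fn)\times^PG$, on which the Kirillov form is symplectic \cite{Na}. Every prime divisor of $\cY^0$ is therefore a prime divisor of $D^+$. This gives a surjection $\Pic(D^+)\to\Pic(\cY^0)$ which preserves the classes $[\Theta]$.

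Now $\cY^0$ is an affine bundle over $P_y\bsl G$. By \eqref{fix},
\[
\Pic(\cY^0)\otimes\Q=X^*(P_y)_F\otimes\Q=X^*(M_Y^0)_F\otimes\Q .
\]
If $\phi$ is the coprime representative of $\Theta\circ\sigma$, the components of $\phi(X)\cdot g$ are sections of the bundle attached to $\chi_{y,\Theta}$. They define $\Theta$ and have no common divisor. Thus $[\Theta]$ corresponds to $\chi_{y,\Theta}$.
\end{proof}

It follows that the $\chi_{y,j}$ span $X^*(M_Y^0)_F\otimes\Q$. Hence $\chi_\nu$ is injective, and ellipticity depends only on the type.

\begin{lem}\label{pos}
Let $\nu$ be elliptic and $P=P_\nu$. There is a real form $\lambda^0$ such that, for every $\nu_1\le\nu$ with parabolic subgroup $P_1$, the form $\lambda^0_{\nu_1}$ is positive on the nonzero points of the closed chamber of $\fa_{P_1}^P$. If $P=G$, one can take $\lambda^0=(1,0,\dots,0)$.
\end{lem}

\begin{proof}
First let $P=G$. The product $p=\prod_{i\ge1}p_i$ is an $L$-equivariant polynomial map $V\to(\det\fg_{>0})^{\otimes2}$. Its zero set is $V\setminus V^0$, because $p_2(x)\neq0$ implies $[\fg_0,x]=\fg_2$. It extends to an equivariant morphism on $\cR$ which vanishes exactly outside $C$. By properness, it descends to a continuous map on $\overline C(\C)$.

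Let $y=(Y_1,\sigma)$ have type $\nu_1$. The restriction of $p$ to $Y_1+\fn_1$ is rational and continuous, hence polynomial. It equals $q\,\phi_{y,0}^{\otimes2}$, where the polynomial $q$ vanishes on every hypersurface in the complement of $C$. The irreducible factors $q_i$ of $q$ satisfy $q_i(X\cdot a)=a^{-\mu_i}q_i(X)$ for $a\in A_{P_1}$, where each $\mu_i$ is a sum of roots in $\fn_1$. By \eqref{chi}, we have $2\chi_{y,0}=\sum n_i\mu_i$ on $\fa_{P_1}$, with all $n_i\ge1$.

Suppose that $H$ lies in the closed chamber and $\chi_{y,0}(H)\le0$. Then $\mu_i(H)=0$ for all $i$. Choose $X\in O\cap(Y_1+\fn_1)$. Since $X^*(G_X^0)_F=0$, each $F$-character of $P_1$ has a multiple which is trivial on the stabilizer of $X$ in $M_{1,Y_1}^0N_1$. That multiple is the character of a relative invariant on $Y_1+\fn_1$, which is a constant times a monomial in the $q_i^{\pm1}$. Hence every $F$-character of $P_1$ vanishes at $H$, and $H=0$.

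For general $P$, define an equivariant map $\Theta$ on $D$ by giving it the value $\det(\fu(Y)+\fn)$ on the fibre of $\nu$ over the base point. Here $Y$ is the $\fm$-component of the underlying element, and $\fu(Y)$ is taken in $\fm$. Choose $\lambda^0$ with $\sum\lambda^0_j[\Theta_j]=[\Theta]$. By Lemma \ref{pic}, $\lambda^0_{\nu_1}$ is the restriction of $\chi_{y,\Theta}$. The map $\Theta\circ\sigma$ depends only on the point of $Y_1+\fn_1\cap\fm$, and the character of $\det\fn$ vanishes on $\fa_{P_1}^P$. Since $\nu$ is elliptic, the open orbit in $Y_1+\fn_1\cap\fm$ contains a rational point $Y$ with $X^*(M_Y^0/A_P)_F=0$. The preceding argument now applies to $M/A_P$.
\end{proof}

\section{Proof of the main results}

For a $C^1$ function $\Psi$ on $\R^{h+1}$ and $\eta>0$, put
\[
\|\Psi\|_\eta=\sup_te^{-\eta\|t\|}\big(|\Psi(t)|+\|\nabla\Psi(t)\|\big),\qquad(S_v\Psi)(t)=\Psi(t-v).
\]
We fix $f$ and set
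\begin{gather*}
I_y(g,\Psi)=\int_{Y+\fn(\A)}f(X\cdot g)\,\Psi(t_y(X,g))\,\d X,\\
K_\nu=\frac1w\sum_{y\in\cS_\nu}I_y,\qquad K_{\nu,P_1}=\sum_{\nu_1\le\nu,\ P_{\nu_1}=P_1}K_{\nu_1}.
\end{gather*}
By \eqref{chi},
\begin{equation}\label{equi}
I_y(pg,\Psi)=\delta_P(p)\,I_y(g,S_{\log|\chi_y(p)|}\Psi)\qquad(p\in M_Y^0(\A)N(\A)).
\end{equation}
The function $K_\nu$ is left invariant under $P(F)N(\A)$.

Let $A_0^+$ be the identity component of $A_{P_0}(\R)$, where $\R$ is embedded diagonally at the archimedean places. In the estimates below, the exponents $c,\eps>0$ may change from line to line. They depend neither on $f$ nor on $\eta$, although the implied constants may. The main estimate is proved in Section \ref{pf1}.

\begin{lem}\label{cusp}
Fix a compact set $\Omega\subset G(\A)$ and $c_0>0$. Let $\eta$ be sufficiently small and $\|\Psi\|_\eta\le1$. Let $\nu'$ be a type with parabolic subgroup $P'$. Let $g\in a\Omega$, where $a\in A_0^+$ satisfies $a^\alpha\ge c_0$ for $\alpha\in\Delta_0^{P'}$, and put $R=2e^{\|H_{P_0}(a)\|}$. Then
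\[
K_{\nu'}(g,\Psi)\ll\delta_{P_0}(a)R^{c\eta}.
\]
If $P\subsetneq P'$ and $B=\min\{a^\alpha\mid\alpha\in\Delta_0^{P'}\setminus\Delta_0^P\}$, then
\[
K_{\nu'}(g,\Psi)-K_{\nu',P}(g,\Psi)\ll\delta_{P_0}(a)R^{c\eta}B^{-\eps}.
\]
\end{lem}

For a type $\nu$ with $P=P_\nu$, define
\begin{gather*}
k_\nu^T(g,\Psi)=\sum_{P_1\subset P}(-1)^{\dim\fa_{P_1}^P}\sum_{\delta\in P_1(F)\bsl P(F)}\widehat\tau_{P_1}^P(H_{P_1}(\delta g)-T)\,K_{\nu,P_1}(\delta g,\Psi),\\
J_\nu^T(\Psi)=\int_\bK\int_{M(F)\bsl M(\A)^1}k_\nu^T(mk,\Psi)\,\d m\,\d k .
\end{gather*}
We denote the unique type with $P_\nu=G$ by $G$. Thus $J_G^T(1)=J_O^T(f)$.

\begin{lem}\label{conv}
For sufficiently small $\eta$, the integral of $|k_\nu^T(mk,\Psi)|$ is $\ll_T\|\Psi\|_\eta$. The estimate in Theorem \ref{main}(1) holds.
\end{lem}

\begin{proof}
Arthur's decomposition \cite[Sections 6 and 7]{A1}, applied to $M$, writes $k_\nu^T(g)$ as $F^P(g,T)K_\nu(g)$ plus the sum over $P_1\subsetneq P_2\subset P$ and $\delta\in P_1(F)\bsl P(F)$ of
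\[
F^{P_1}(\delta g,T)\,\sigma_{P_1}^{P_2}(H_{P_1}(\delta g)-T)\sum_{P_1\subset P_3\subset P_2}(-1)^{\dim\fa_{P_3}^P}K_{\nu,P_3}(\delta g).
\]
The first term has compact support and is bounded by Lemma \ref{cusp}.

Unfold one of the other terms. By \cite[Section 6]{A1}, its support is represented by points of $N_2(\A)a\Omega$ with $a^\beta\ge c_0$ for $\beta\in\Delta_0^{P_2}$, where $\Omega$ and $c_0$ are fixed. Moreover, for $H=H_{P_0}(a)$ there is $\alpha\in\Delta_0^{P_2}\setminus\Delta_0^{P_1}$ with
\[
\alpha(H)>\alpha(T),\qquad\|H\|\ll1+\|T\|+\alpha(H).
\]
Group the $P_3$ into pairs whose sets of simple roots differ by $\alpha$. By Lemma \ref{cusp}, the alternating sum is
\[
\ll\|\Psi\|_\eta\,\delta_{P_0}(a)\,e^{c\eta\|H\|-\eps\alpha(H)}.
\]
For small $\eta$, this is integrable against $\delta_{P_0}(a)^{-1}\d H$. If $T$ stays in a closed subcone of the open chamber, then $\alpha(H)\gg\|H\|+\|T\|$. For $\Psi=1$ we may take $\eta$ as small as we wish, and the integral is $\ll e^{-\eps'\|T\|}$.
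\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $\eta$ as in Lemma \ref{conv}. That lemma gives convergence and the estimate in (1). The sum formula follows from the observation after \eqref{chain}. The argument of \cite[Section 2]{A2} uses only convergence and the invariance properties of the kernels, and it gives
\begin{equation}\label{var}
J_O^{T+T'}(f)=\sum_\nu J_\nu^T(1)\,\gamma_{P_\nu}(T').
\end{equation}
Here $\gamma_P$ is a homogeneous polynomial of degree $\dim\fa_P$, positive on the open chamber. This proves (1).

Let $\cZ_\nu(\Psi)$ be the integral of $K_\nu(mk,\Psi)$ over $M(F)\bsl M(\A)^1\times\bK$. Write $P_1=P_{\nu_1}$. Langlands' combinatorial lemma gives
\[
K_\nu(g,\Psi)=\sum_{\nu_1\le\nu}\ \sum_{\delta\in P_1(F)\bsl P(F)}\tau_{P_1}^P(H_{P_1}(\delta g)-T)\,k_{\nu_1}^T(\delta g,\Psi).
\]
Integrating and using \eqref{res} and \eqref{equi}, we obtain
\begin{equation}\label{inv}
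\cZ_\nu(\Psi)=\sum_{\nu_1\le\nu}\int_{\fa_{P_1}^P}\tau_{P_1}^P(H-T)\,J_{\nu_1}^T(S_{\chi_{\nu_1}(H)}\Psi)\,\d H .
\end{equation}
By Lemma \ref{conv}, this is justified whenever $\|S_{\chi_{\nu_1}(H)}\Psi\|_\eta$ is integrable over each of these cones. In the two applications below, the same holds for nonnegative majorants of $|f|$ and $|\Psi|$, so all sums and integrals in $\cZ_\nu(\Psi)$ converge absolutely.

The function $J_{\nu_1}^T(e^\lambda)$ is holomorphic for $\|\Re\lambda\|<\eta$. For every type $\nu$, define a meromorphic function there by
\begin{equation}\label{Znu}
\zeta_\nu(\lambda)=\sum_{\nu_1\le\nu}\frac{e^{-\lambda_{\nu_1}(T_{P_1}^P)}}{\widehat\theta_{P_1}^P(\lambda_{\nu_1})}\,J_{\nu_1}^T(e^\lambda),
\end{equation}
where $T_{P_1}^P$ is the projection of $T$ to $\fa_{P_1}^P$. The denominators do not vanish identically, because $\chi_{\nu_1}$ is injective.

Suppose that $\nu$ is elliptic. By Lemma \ref{pos}, formula \eqref{inv} applies to $\Psi=e^\lambda$ when $\Re\lambda$ is small and lies in an open cone around $\lambda^0$. It gives $Z_\nu(f,\lambda)=\zeta_\nu(\lambda)$, which proves (2).

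Suppose that $\nu$ is not elliptic. We claim that $\zeta_\nu=0$. For compactly supported $\Psi$ we have $\|S_v\Psi\|_\eta\ll e^{-\eta\|v\|}$, so \eqref{inv} applies. The vectors $\log|\chi_y(p)|$ with $p\in M_Y^0(\A)\cap M(\A)^1$ form the annihilator of
\[
\Big\{\lambda\ \Big|\ \sum_j\lambda_j\chi_{y,j}\in X^*(M)_F\otimes\R\Big\}.
\]
This annihilator is independent of $y\in\cS_\nu$, and it contains a vector $v\ne0$ by Lemma \ref{pic}. Split $\cS_\nu$ into $M(F)$-orbits, unfold, and integrate first over the quotient of the unimodular group $M_Y^0(\A)\cap M(\A)^1$ by $M_Y^0(F)$. Then \eqref{equi} shows that $\cZ_\nu(S_v\Psi)=\cZ_\nu(\Psi)$.

Let $\partial$ be the product of the operators $1-S_{\chi_{\nu_1}(H')}$, where $\nu_1\le\nu$ and $H'$ runs over generators of the edges of the chamber in $\fa_{P_1}^P$. When \eqref{inv} is applied to $\partial\Psi$, each integral over a cone telescopes to an integral over a parallelepiped. The resulting expression $\ell(\Psi)$ is continuous for $\|\cdot\|_\eta$. It satisfies $\ell(e^\lambda)=\partial(\lambda)\zeta_\nu(\lambda)$, where $\partial e^\lambda=\partial(\lambda)e^\lambda$ and $\partial(\lambda)\not\equiv0$. For $\|\Re\lambda\|<\eta$, the function $e^\lambda$ is a limit of compactly supported functions. Therefore $(1-e^{-\lambda(v)})\,\ell(e^\lambda)=0$, and the claim follows.

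Finally, the Laplace transform of Langlands' lemma states that
\[
\sum_{P\supset P_1}(-1)^{\dim\fa_P}\,\widehat\theta_{P_1}^P(\mu)^{-1}\theta_P(\mu)^{-1}
\]
is $1$ for $P_1=G$ and $0$ otherwise. Together with \eqref{res} and \eqref{Znu}, this gives
\[
\sum_\nu(-1)^{\dim\fa_{P_\nu}}\frac{e^{-\lambda_\nu(T)}}{\theta_{P_\nu}(\lambda_\nu)}\,\zeta_\nu(\lambda)=J_G^T(e^\lambda).
\]
Only elliptic types contribute on the left. The right side is holomorphic and equals $J_O^T(f)$ at $\lambda=0$. This proves (3).
\end{proof}

Theorem \ref{order} needs one more fact, which is proved in Section \ref{pf2}.

\begin{lem}\label{depth}
The maximum of $\dim\fa_{P_\nu}$ over all types is $b(O)+r(O)$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{order}]
If $\dim\fa_{P_\nu}$ is maximal, then $\nu$ is a minimal type and $k_\nu^T=K_\nu$. Hence $J_\nu^T(1)>0$ when $f\ge0$ is positive on a sufficiently large compact set. The assertion about the degree follows from \eqref{var} and Lemma \ref{depth}.

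Let $r(O)=0$ and $\lambda^0=(1,0,\dots,0)$. For $x\in V^0(F)$, the coset $x+\fg_{>2}$ is a $U$-orbit. Thus $O$ is the disjoint union of the translates of $(O\cap V(F))+\fg_{>2}(F)$ by $Q(F)\bsl G(F)$. After unfolding, the integration over $U(F)\bsl U(\A)$ turns the sum over $\fg_{>2}(F)$ into an integral over $\fg_{>2}(\A)$, as in \cite{Rao}. This gives $Z_G(f,s\lambda^0)=Z_O(f,s)$.

By Lemma \ref{pos}, this integral converges absolutely for small $\Re s>0$. It then converges for all $\Re s>0$, because $\delta_Q(l)^{-2}$ is the height of $p(x\cdot l)$, which is bounded on the support of $\varphi$. Formula \eqref{Znu} becomes
\[
Z_O(f,s)=\sum_\nu s^{-\dim\fa_{P_\nu}}\,\frac{e^{-s\lambda^0_\nu(T)}}{\widehat\theta_{P_\nu}^G(\lambda^0_\nu)}\,J_\nu^T(e^{s\lambda^0}).
\]
The numbers $\widehat\theta_{P_\nu}^G(\lambda^0_\nu)$ are positive. For $f$ as above, the terms of highest order cannot cancel, and Lemma \ref{depth} completes the proof.
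\end{proof}

\begin{proof}[Proof of Corollary \ref{g2}]
Let $\alpha_1$ and $\alpha_2$ be the short and long simple roots. Among proper Levi subalgebras, $C$ is induced only from the zero orbits of $\fm_1$ and $\fm_2$. The space $\fn_1\cap\fn_2$ consists of the elements of $\fn_2$ whose cubic form vanishes at a fixed point of $\bP^1$. Each element of $\fn_1\cap C$ is $M_1$-conjugate into this space over its field of definition. So $\cP_X$ consists of $G$, the canonical parabolic subgroup, and one conjugate of $P_1$ for each root of the cubic form. We may take $\cG=S_3$, and then $\Gamma_{P_1}(0)=S_2$ and $\Gamma_{P_2}(0)=S_3$.

For $\Gamma=1$ and $\Gamma=A_3$, the only type is $G$. Each of the other two classes has one further type $\nu$. There $\dim\Lambda=1$ by Lemma \ref{depth}, and $[\Theta_0]\ne0$ by Lemma \ref{pos}, so we take $h=0$.

For $P_2$, the map $\phi_{y,0}$ is constant of weight $3\varpi_2$. Thus $\chi_\nu=3\varpi_2$ and $Z_\nu(f,s)=\vol_{M_2}\int_{\fn_2(\A)}f_\bK(X)\,\d X$. For $P_1$, the line $\det\fn_2$ generates the four-dimensional representation of $M_1$, and $\phi_{y,0}(X)$ is the cube of $\bar X$. Thus $\chi_\nu=3(\varpi_2-\alpha_1-\alpha_2)=3\varpi_1$ and
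\[
Z_\nu(f,s)=\vol_{M_1}\int_{\fn_1(\A)}f_\bK(X)\,\|\bar X\|^{3s}\,\d X .
\]
In both cases, Theorem \ref{main} gives
\[
J_\Gamma^T(f)=\lim_{s\to0}\Big(Z_\Gamma(f,s)-\frac{e^{-3sT_j}}{3s}Z_\nu(f,s)\Big),
\]
and we take constant terms.
\end{proof}

\begin{proof}[Proof of Corollary \ref{malle}]
Here $\fg_1=0$ and $r(O)=0$. We recall the geometry from \cite{WY,Bh1,Bh2}. The stabilizer in $L$ of a split point is the constant group $S_n$, and a point $x\in V^0$ defines $n$ points in general position in $\bP^{n-2}$. The hypersurface $S=V\setminus V^0$ is geometrically irreducible. At its general point, two of the $n$ points coalesce with simple branching. The resulting scheme determines $x$ up to the subgroup of $L$ which acts trivially on $\bP^{n-2}$. Every permutation of its $n-2$ simple points is induced by a projective automorphism of the scheme, and hence by an element of the stabilizer of $x$ in the connected group $L$.

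We may take $\cG=S_n\times\Gal(F'/F)$ for a sufficiently large finite Galois extension $F'$. Then $I_S=S_2$ and $\cG_S=S_2\times S_{n-2}\times\Gal(F'/F)$, so $\cG/\cG_S$ is the set of transpositions. The algebras with group $\Gamma$ form the union of the monodromy classes $O$ whose groups $\Gamma'\subset\cG$ project onto $\Gamma$. For such a class, $b(O)$ counts the $\Gamma$-orbits of transpositions $\gamma$ with $(\gamma,1)\in\Gamma'$.

This number is largest for $\Gamma'=\Gamma\times\Gal(F'/F)$, where it has the stated value. That group occurs, since every subgroup of $S_5$ has a regular realization over $\Q$. Theorem \ref{order} and the positivity of the leading coefficients finish the proof.
\end{proof}

\section{Proofs of two lemmas}

\subsection{Proof of Lemma \ref{cusp}}\label{pf1}

Let $\fo$ be the ring of integers of $F$, with a fixed $\Z$-basis. A \emph{cube of side $\ell$} in $\fo^n$ is a translate of $\{0,\dots,\ell-1\}^{n[F:\Q]}$. A hypersurface of bounded degree contains a proportion $\ll\ell^{-1}$ of any such cube. We call a point or a cube \emph{moderate} if its coordinates have height $\ll R^c$. A vector of polynomials is moderate if it has bounded degree and height $\ll R^c$.

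\medskip
\emph{Step 1: common divisors.} Let $\phi$ be a moderate vector of coprime polynomials in $n$ variables, scaled to have integral coefficients of size $\ll R^c$. For $x\in\widehat\fo^{\,n}$, let $\fc(x)$ be the greatest common divisor of the components of $\phi(x)$, divided by the content of $\phi$. If this is an infinite product of primes, put $\N\fc(x)=\infty$. We claim that, in a moderate cube of side $\ell$, the proportion of $x$ with $\N\fc(x)\ge E$ is
\begin{equation}\label{gcd}
\ll R^\eta\min(\ell,E)^{-\eps}\qquad(E\ge1,\ \eta>0).
\end{equation}

We use induction on $n$, the case $n=0$ being trivial. Write $x=(x',x_n)$. The coefficients of $\phi$ with respect to $x_n$ form a coprime vector in $x'$ with the same content. Let $\fc'(x')$ be the corresponding ideal. The components of $\phi$ are coprime in $F(x')[x_n]$. By Cramer's rule, some $\fo[x]$-linear combination of them is a nonzero polynomial $\rho(x')$ of bounded degree, with coefficients $\ll R^c$.

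Discard the $x'$ with $\rho(x')=0$ or $\N\fc'(x')\ge E^{1/2}$. Their proportion is acceptable by induction. For each remaining $x'$, the ideal $\fc(x)$ divides $\rho(x')$, so it takes $\ll R^\eta$ values $\fd$. Suppose that $\fd$ occurs for $\deg\phi+1$ values of $x_n$ in a cube of side $\ell_1$. By interpolation, $\fd$ divides $\fc'(x')$ times their Vandermonde determinant, so $\N\fd\ll E^{1/2}\ell_1^c$. Take $\ell_1$ to be a small power of $\min(\ell,E)$, which we may assume large. Then each $\fd$ of norm at least $E$ occurs at most $\deg\phi$ times in each such cube. This proves \eqref{gcd}.

Next we show that
\begin{equation}\label{tail}
\sum_{\N\fd\ge E}(\N\fd)^\eps\,\vol\{x\in\widehat\fo^{\,n}\mid\fd\text{ divides }\fc(x)\}\ll R^\eta E^{-\eps}.
\end{equation}
Consider the range $E\le\N\fd<2E$. Each condition is periodic modulo $\N\fd$, so its volume is at most a constant times its proportion in a cube of side $\lceil2E^2\rceil$ at the origin. A point of this cube with $\phi(x)\ne0$ is counted $\ll(RE)^\eta$ times, and only if $\N\fc(x)\ge E$. The other points have proportion $\ll E^{-2}$ and are counted $\ll E$ times. Apply \eqref{gcd} with $RE$ in place of $R$ and with a smaller $\eta$, decrease $\eps$, and sum over dyadic ranges. This gives \eqref{tail}. In particular, $\N\fc(x)$ is finite almost everywhere.

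\medskip
\emph{Step 2: specialization.} Cover $C$ by finitely many affine open sets $C'$, each defined in $\overline C$ by the nonvanishing of a polynomial. We may assume that, over $C'$, the coverings $\tilde C$ and $D$ are given by equations $\tilde q(X,\xi)=0$ and $q(X,\xi)=0$ which are monic in $\xi$ with coefficients in $F[\fg]$. We may also assume that each $\Theta_j$ is given there by polynomials in $(X,\xi)$ without a common zero.

Let $Y\in\fm(F)$ be nilpotent and moderate. If $C$ is dense in $Y+\fn$, choose $C'$ meeting $Y+\fn$. The sections $\sigma$ correspond to the factors of $q(Y+x,\xi)$ which are linear in $\xi$. The vector $\phi_{y,j}$ is obtained by substituting $\sigma$ into $\Theta_j$ and cancelling a common factor. By Gelfond's inequality, factors of moderate polynomials are moderate. Hence all $\phi_{y,j}$ are moderate, uniformly in $Y$.

Call $Y'\in Y+(\fn\cap\fm')(F)$ \emph{good} if restriction is a bijection from the elements of $\cS_P$ above $Y$ to those of $\cS_{P'}$ above $Y'$, and if it leaves the components of each $\phi_{y,j}$ coprime. We claim that, in a moderate cube of side $\ell$, the proportion of $Y'$ which are not good is
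\begin{equation}\label{bad}
\ll R^\eta\ell^{-\eps}.
\end{equation}

Outside a hypersurface of bounded degree, $Y'+\fn'$ meets the orbit which is dense in $Y+\fn$. This settles the case in which that orbit is not $C$, since both sets are then empty. Coprimality says that the common zero set has codimension at least two. By elimination theory, it too is preserved outside a hypersurface of bounded degree. It remains to ensure that $\Gamma_{P'}(Y')=\Gamma_P(Y)$.

We use the effective Hilbert irreducibility theorem of \cite[Section 1.3]{CDHNV}, in the version for number fields proved in the same paper. It gives the following statement.
\begin{quote}
Let $q_1\in F[x_1,\dots,x_n,\xi]$ be irreducible, of bounded degree, of positive degree in $\xi$, and of height at most $R_1\ge2$. In the cube of side $\ell\ge2$ at the origin, the proportion of $x$ for which $q_1(x,\xi)$ is reducible is $\ll(\log R_1\ell)^c\ell^{-\eps}$.
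\end{quote}
Take for $q_1$ an irreducible factor of $\tilde q(Y+x,\xi)$. Its degree in $\xi$ is $|\Gamma_P(Y)|$, and it stays moderate under moderate translations. If $X=Y+x$ lies in $C'$ and $q_1(x,\xi)$ is irreducible, then $\Gamma(X)=\Gamma_P(Y)$. By \eqref{chain}, a coset $Y'+\fn'$ with $\Gamma_{P'}(Y')\ne\Gamma_P(Y)$ contains no such $X$. Apply the statement to the product of the given cube with a cube of the same side in $\fn'$. This proves \eqref{bad}.

\medskip
\emph{Step 3: sums and integrals.} Choose a basis of $\fg(F)$ consisting of weight vectors for $A_{P_0}$. Scale it so that $f(X\cdot g)\ne0$ forces the finite coordinates of $X$ into $\widehat\fo$, for all $g\in a\Omega$. Let $y\in\cS_P$ with $Y$ moderate, and put
\[
\Sigma_y=\sum_{X\in C\cap(Y+\fn(F))}f(X\cdot g)\,\Psi(t_y(X,g)).
\]
Every contributing $X$ is moderate and satisfies $\phi_{y,j}(X)\ne0$. Hence $\|t_y(X,g)\|\ll\log R$, and each term is $\ll R^{c\eta}$. We claim that
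\begin{equation}\label{riem}
I_y\ll\delta_P(a)R^{c\eta},\qquad I_y-\Sigma_y\ll\delta_P(a)R^{c\eta}B^{-\eps}.
\end{equation}
In the second estimate, we assume that $B$ is large and that $a^\beta\gg B$ for all roots $\beta$ in $\fn$.

Write $X=Y+(u\cdot a^{-1},x)$. Here $u$ lies in a fixed compact box of $\fn(F\otimes\R)$ and $x\in\widehat\fo^{\,n}$, with $n=\dim\fn$. The Jacobian is $\delta_P(a)$, and $t_y=t_\infty(u)+t_{\mathrm{fin}}(x)$. Let $\fc(x)$ belong to the coprime vector $\bigotimes_j\phi_{y,j}$. By Gauss's lemma, it is the product of the ideals belonging to the factors. Thus
\[
e^{\|t_{\mathrm{fin}}(x)\|}\ll(R\,\N\fc(x))^c .
\]
Each component of $t_\infty$ is a sum, over the archimedean places, of fixed multiples of $\log|\psi(u)|$. Here $\psi$ is a polynomial map of bounded degree, and its maximum $m_\psi$ on the box satisfies $R^{-c}\ll m_\psi\ll R^c$. By the Remez inequality \cite{BG}, the set $|\psi|\le\kappa m_\psi$ has measure $\ll\kappa^\eps$. Together with \eqref{tail}, this shows that for small $\eta$
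\begin{equation}\label{mom}
\iint e^{2\eta(\|t_\infty(u)\|+\|t_{\mathrm{fin}}(x)\|)}\,\d u\,\d x\ll R^{c\eta}.
\end{equation}
The first estimate in \eqref{riem} follows.

For the second, tile $\fn(F\otimes\R)$ by real cubes of side $\ell=\lfloor B^{1/2}\rfloor$. In the coordinate $u$, the tiles have diameter $\ll B^{-1/2}$. Discard those which meet one of the sets $|\psi|\le B^{-1/4}m_\psi$. On such a tile $|\psi|\ll B^{-1/4}m_\psi$, so they form a proportion $\ll B^{-\eps}$ of the box. Their contribution to $\Sigma_y$ is acceptable by the bound on each term. Their contribution to $I_y$ is acceptable by \eqref{mom} and the Cauchy--Schwarz inequality.

On each remaining tile, $t_\infty$ varies by $\ll B^{-1/4}$ and the factor $f$ by $\ll B^{-1/2}$. We may therefore freeze $u$ in both the sum and the integral. The integrand becomes a function $\Phi(x)$ on $\widehat\fo^{\,n}$. We must compare its mean with its average over the lattice points of the tile, where points outside $C$ are omitted.

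Choose a fixed ideal $\fq$ which is sufficiently divisible in terms of $f$, $\Omega$ and the local heights. If $\fc(x)=\fc(x')=\fd$ and $x\equiv x'$ modulo $\fq\fd$, the ultrametric inequality shows that the local heights agree at every finite place. Hence $\Phi(x)=\Phi(x')$. On the set $\fc=\fd$, the function $\Phi$ thus agrees with a function $\Phi_\fd\ll(R\,\N\fd)^{c\eta}$ which is periodic modulo $\fq\fd$. Wherever $\N\fc(x)$ is finite, M\"obius inversion gives
\[
\Phi(x)=\sum_{\fd\fe\mid\fc(x)}\mu(\fe)\,\Phi_\fd(x).
\]

Put $E=B^{1/10}$. There are $\ll E^2$ terms with $\N(\fd\fe)<E$, and each has an integer period $\ll E$. They give a total error $\ll R^{c\eta}E^3/\ell$. This also accounts for the points outside $C$, which lie on a hypersurface of bounded degree. The other terms contribute $\ll R^{c\eta}E^{-\eps}$ to the mean, by \eqref{tail}. They satisfy the same bound on the lattice average, by \eqref{gcd} and the divisor bound. Summing over the tiles proves \eqref{riem}.

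\medskip
\emph{Step 4: conclusion.} The elements $Y'\in\fm'(F)$ which contribute to $K_{\nu'}$ are integral, and their coordinates of weight $\beta$ are $\ll a^\beta$. They are moderate, and their number is $\ll\delta_{P_0}(a)/\delta_{P'}(a)$. The first estimate of the lemma follows from \eqref{riem}. It implies the second one when $B$ is bounded.

Let $B$ be large. Multiply $a$ by an element $a'\in A_0^+\cap A_{P'}(\R)$ with $\|H_{P_0}(a')\|\ll\log R$, so that afterwards $a^\alpha\ge B$ for all simple roots outside $\Delta_0^P$. By \eqref{res} and \eqref{equi}, this multiplies both kernels by $\delta_{P_0}(a')$ and translates $\Psi$ by the same vector. Undoing the translation costs a factor $R^{c\eta}$ in the norm. We may therefore assume that $a^\beta\gg B$ for all roots in $\fn$.

Every contributing $Y'$ now lies in $\fp$, since its other coordinates are integral and small. So $Y'\in Y+\fn\cap\fm'$, where $Y\in\fm(F)$ is nilpotent and moderate. In both kernels, the number of relevant $Y$ is $\ll\delta_{P_0}(a)/\delta_P(a)$.

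Fix $Y$. Then $Y'$ ranges over a box with sides $\gg B$ and with $\ll\delta_P(a)/\delta_{P'}(a)$ points. By \eqref{bad} and \eqref{riem}, the $Y'$ which are not good contribute $\ll\delta_P(a)R^{c\eta}B^{-\eps}$ to $K_{\nu'}$. The same bound holds for their contribution to each $\Sigma_y$.

For good $Y'$, the elements $y'\in\cS_{\nu'}$ above $Y'$ are exactly the restrictions of the $y\in\cS_P$ above $Y$ whose type is $\le\nu'$, and $t_{y'}$ is the restriction of $t_y$. For each such $y$, two applications of \eqref{riem} show that the quantities
\[
\sum_{Y'\text{ good}}I_{y'},\qquad\sum_{Y'\text{ good}}\Sigma_{y'},\qquad\Sigma_y,\qquad I_y
\]
differ by $\ll\delta_P(a)R^{c\eta}B^{-\eps}$. Summing over $y$ and $Y$ proves the lemma. \qed

\subsection{Proof of Lemma \ref{depth}}\label{pf2}

Lemma \ref{pic} gives $\dim\fa_{P_\nu}\le\dim\Lambda=b(O)+r(O)$. For the reverse inequality, we construct a parabolic subgroup over $\C$ and descend it to $F$. The connected centre acts trivially on $D$, so we may assume that $G$ is semisimple. In this subsection, parabolic subgroups need not be standard or rational.

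Let $P=MN$, and let $D_M$ be a connected equivariant covering of a nilpotent $M$-orbit. Let $\cX_M$ be the normalization of the orbit closure in $D_M$, and put
\[
\cY_P=(\cX_M\times\fn)\times^PG .
\]
Here $P$ acts on $\cX_M\times\fn=\cX_M\times_\fm\fp$. The variety $\cY_P$ is normal, and it is finite over $\fg\times P\bsl G$. A \emph{presentation} of $D_\C$ is an equivariant isomorphism over $\fg$ of $D_\C$ with the open orbit of some $\cY_P$. We call it \emph{minimal} if $D_M$ has no presentation by a proper parabolic subgroup of $M$. We use the following theorem (\cite[Proposition 4.1 and Corollary 4.3]{Mat}, \cite[Sections 2.4 and 7.1]{LMM}).
\begin{quote}
A minimal presentation exists. For every minimal presentation, $\cX_M$ and $\cY_P$ are $\Q$-factorial and have terminal singularities.
\end{quote}

For any presentation, $(D_M\times\fn)\times^PG$ is symplectic and its complement in $\cY_P$ has codimension at least two. Hence every prime divisor of $\cY_P$ is one of $D^+_\C$. By properness, the rational map $D^+_\C\dashrightarrow\cY_P$ is defined in codimension one. For $\chi\in X^*(P)$, let $\cL_\chi$ be the line bundle on $\cY_P$ pulled back from $P\bsl G$, with signs such that it is globally generated for dominant $\chi$. Let $j_P(\chi)$ be the class of its pullback in $\Pic(D^+_\C)\otimes\Q$.

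For a minimal presentation, terminality shows that $\cY_P$ and $D^+_\C$ have the same prime divisors. The class group of the $\Q$-factorial cone $\cX_M$ is torsion. Therefore $j_P$ is surjective after tensoring with $\Q$.

\medskip
\emph{Step 1.} Let $\mu\in\Lambda$ be an ample class. We show that a positive multiple of $\mu$ equals $j_P(\chi)$ for some presentation and some $\chi$ which is ample on $P\bsl G$.

Start with a minimal presentation. After scaling, $\mu=j_P(\chi)$, and the base locus of $\cL_\chi$ has codimension at least two in $\cY_P$. Suppose that $\chi$ is negative on the coroot of a simple root $\alpha$ of $P$. Let $P'=MN'$ be adjacent to $P$ across $\alpha$, and let $P''$ be the group generated by $P$ and $P'$. Let $\fz$ be the centre of $\fm$, and consider the family
\[
\widehat\cY_P=(\fz\times\cX_M\times\fn)\times^PG
\]
over $\fz$, whose central fibre is $\cY_P$. Define $\widehat\cY_{P'}$ in the same way. Over the regular set $\fz^{\mathrm{reg}}$, both families equal $(\fz^{\mathrm{reg}}\times\cX_M)\times^MG$. They are normal, and their maps to $\fz\times\fg\times P''\bsl G$ are projective and generically finite. So they have a common Stein factorization $\widehat\cY$.

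Let $\cU\subset\widehat\cY$ be the open set over which both maps have finite fibres. Both maps are isomorphisms over $\cU$. A curve contracted by $\cY_P\to\widehat\cY$ has negative $\cL_\chi$-degree, so it lies in the base locus. The varieties $\cY_P$ and $\cY_{P'}$ are irreducible, of the same dimension, and have the same image in $\widehat\cY$. The fibres of $\cY_{P'}$ over this image are therefore finite outside codimension two. Hence $\cU$ contains an open subset of $\cY_P$ whose complement has codimension at least two. This subset is $G$-stable and contains $D_\C$, so $\cY_{P'}$ gives another minimal presentation.

The two line bundles on $\cU$ attached to $\chi$ agree over $\fz^{\mathrm{reg}}$. The inverse images of the root hyperplanes are principal prime divisors, so the bundles are isomorphic on $\cU$. Restriction to the central fibre gives $j_{P'}(\chi)=j_P(\chi)$.

Passing from $P$ to $P'$ lowers the number of reduced positive roots which pair negatively with $\chi$. After finitely many steps, $\chi$ is dominant. Replace $P$ by the largest parabolic subgroup containing it to which $\chi$ extends. Induction in stages gives a presentation for this subgroup, and $\chi$ is now ample.

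\medskip
\emph{Step 2.} Fix $z\in D(F)$ above $X\in O$. Conjugate the presentation of Step 1 so that $z$ maps to the base point of $P\bsl G$. Then $P\in\cP_X$. We show that $\mu$ determines $P$ and $\chi$.

The bundle $\cL_\chi$ is ample relative to $\fg$. Its powers have the same sections on $\cY_P$ and on $D^+_\C$, by the comparison of divisors above. Hence
\[
\cY_P=\operatorname{Proj}\bigoplus_{n\ge0}H^0(D^+_\C,n\mu),
\]
compatibly with the embedding of $D_\C$. A power of the dilation action on $C$ lifts uniquely to $D_\C$. It extends to $\cY_P$ and contracts it onto the zero section $P\bsl G$. Thus $P$ is the stabilizer of the limit of $z$, and $\chi$ is recovered by restricting the line bundle to the zero section.

Since $z$ and $\mu$ are fixed by $\mathrm{Aut}(\C/F)$, both $P$ and $\chi$ are defined over $F$.

\medskip
\emph{Step 3.} The ample cone is convex and spans $\Lambda$. By Steps 1 and 2, it is covered by the subspaces $j_P(X^*(P)_F\otimes\Q)$, where $P$ runs over the finitely many $F$-rational members of $\cP_X$ that arise in Step 2. One of these subspaces is therefore all of $\Lambda$, and for this $P$ we have $\dim\fa_P\ge\dim\Lambda$.

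After conjugation by $G(F)$, we may assume that $P$ is standard. Let $Y$ be the $\fm$-component of $X$. The fibre of $\cY_P\to\cX_M\times^PG$ through $z$ maps isomorphically onto $Y+\fn$. It gives a section $\sigma$ of $D$ over $C\cap(Y+\fn)$ through $z$. This section is unique, hence defined over $F$. So $\Gamma_P(Y)$ is conjugate to a subgroup of $\Gamma$. By \eqref{chain}, it also contains $\Gamma(X)=\Gamma$. Thus $(Y,\sigma)\in\cS_P$, and its type has the required dimension. \qed

\end{document}
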